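\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Main Theorem}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\newtheorem*{notn}{Notation}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\T}{^{\mathsf{T}}}
\newcommand{\G}{\widehat{G}}

\begin{document}

\title[A superlinear bound in Hurwitz's problem]{Sums of squares
formulas, polarization, and a superlinear bound in Hurwitz's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 11E25; Secondary 15A69, 20N05}
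\keywords{Sums of squares formulas, Hurwitz problem, polarization,
code loops}

\begin{abstract}
Let $S_\R(n)$ be the least $N$ for which
$(u_1^2+\dots+u_n^2)(v_1^2+\dots+v_n^2)$ is a sum of $N$ squares of
real bilinear forms.  We show that $S_\R(n)\ge cn^{16/13}$ for an
absolute constant $c>0$.  To our knowledge, the best earlier lower
bounds were $(2-o(1))n$ for real coefficients and order $n^{6/5}$ for
integer coefficients.  More generally, a real formula of size $[r,s,N]$
has $N\ge c(rs)^{8/13}$.  The method has a parallel in Hsu's study of code
loops.  We attach an error term to the multiplication, polarize to see
that it is skew, and evaluate a triple product in two ways.  One
evaluation gives zero, while the other is large if $N$ is small.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

An identity
\begin{equation}\label{eq:sos}
(u_1^2+\dots+u_r^2)(v_1^2+\dots+v_s^2)=f_1^2+\dots+f_N^2,
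\end{equation}
in which each $f_z$ is bilinear in $u$ and $v$, is called a {\it sums of
squares formula of size $[r,s,N]$} (see Shapiro~\cite{shapiro}).  In
1898, Hurwitz~\cite{hurwitz98} proved that the size $[n,n,n]$ occurs
only for $n=1,2,4,8$, and asked which other sizes occur.  For a ring
$R$, let $S_R(n)$ be the least $N$ for which there is a formula of size
$[n,n,N]$ with coefficients in $R$.  The formulas of Radon~\cite{radon}
and Hurwitz~\cite{hurwitz23} give $S_\R(n)\le S_\Z(n)=O(n^2/\log n)$.

Lower bounds over $\R$ have mostly come from topology, beginning with
Stiefel and Hopf~\cite{hopf}.  The best of them is
$S_\R(n)\ge(2-o(1))n$; see James~\cite{james}, Lam~\cite{lam}, and the
account in~\cite{hwy:circuits}.  An argument which uses only the absence
of zero divisors cannot pass $2n-1$, since polynomial multiplication has
no zero divisors.  For integer coefficients, Hrube\v{s}, Wigderson, and
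Yehudayoff~\cite{hwy:integer} proved by combinatorial means that
$S_\Z(n)=\Omega(n^{6/5})$.  In the other direction,
Hrube\v{s}~\cite{hrubes} proved that $S_\C(n)=O(n^{1.62})$.  As far as
we know, it has remained open whether $S_\R(n)$ grows faster than
linearly.

In this paper, we show that it does.

\begin{mainthm}\label{main:power}
There is an absolute constant $c>0$ such that every real formula of size
$[r,s,N]$ satisfies $N\ge c(rs)^{8/13}$.  In particular,
$S_\R(n)\ge cn^{16/13}$.
\end{mainthm}

Since $16/13>6/5$, this also improves the known bound for integer
formulas.  If we accept a smaller exponent, the proof becomes much
shorter and gives a small explicit constant.

\begin{mainthm}\label{main:explicit}
Every real formula of size $[r,s,N]$ satisfies
$N\ge\frac14(rs)^{3/5}$.  In particular, $S_\R(n)\ge\frac14n^{6/5}$.
\end{mainthm}

Our argument has a parallel in Hsu's analysis of Moufang loops of class
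2~\cite{hsu}.  There, a multiplication is described by error terms
$\sigma$, $\chi$, and $\alpha$ (powers, commutators, and associators),
which are related by polarization.  Evaluating one product along two
routes shows that $\alpha^3$ is both symmetric and skew, whence
$\alpha^6=1$.  For code loops, the same calculus decides exactly when
the multiplication table is a sums of squares formula (Example
\ref{exmp:codeloop}).

A general formula has no underlying loop, but it does have an error
term, namely, the difference $W=G-I$ between its Gram matrix and the
identity.  We study $W$, with inequalities in place of
the group law.  (No theorem of~\cite{hsu} is needed outside Example
\ref{exmp:codeloop}.)  The argument runs as follows.
\begin{list}{}{%
	\setlength{\leftmargin}{7em}
	\setlength{\labelwidth}{5.5em}
	\setlength{\labelsep}{1em}}
\item[\bf Section \ref{sect:polar}.]  Polarization shows that $W$ is
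skew under an exchange of indices (Theorem \ref{thm:polar}).
\item[\bf Section \ref{sect:triple}.]  A triple product of copies of
$W$, evaluated on a {\it split tensor}, is both symmetric and skew, and
so vanishes.  This bounds a product of three copies of $G$ by products
of two (Theorem \ref{thm:triple}).
\item[\bf Section \ref{sect:exchange}.]  For two particular split
tensors, a sequence of exchanges shows that the product of three copies
of $G$ is large (Theorems \ref{thm:first} and \ref{thm:second}).
\item[\bf Section \ref{sect:explicit}.]  Comparing the two estimates, we
obtain Main Theorem \ref{main:explicit}.
\item[\bf Section \ref{sect:power}.]  We estimate the products of two
copies more carefully, and obtain Main Theorem \ref{main:power}.
\end{list}

Several of our tools come from elsewhere.  Partial transposition (see
Peres~\cite{peres}) and realignment are standard in quantum information
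theory.  So is the device of testing a tensor power on vectors which are
entangled across its factors; compare Hayden and Winter~\cite{hw}.
Evaluating a closed tensor contraction by local relations is the method
of Rost's proof~\cite{rost} of the $1,2,4,8$ theorem.

\section{Background and notation}
\label{sect:background}

\begin{notn}
All vector spaces are real and Euclidean.  We put $X=\R^r$, $Y=\R^s$,
$d=rs$, and $n=\sqrt{d}$.  The indices $a$ and $x$ (possibly with
subscripts or primes) run from 1 to $r$, the indices $b$ and $y$ from 1
to $s$, and the index $z$ from 1 to $N$.  The entries of a matrix $M$ on
$X\otimes Y$ are written $M(ab,a'b')$.

For tensors and matrices, $\ip{\cdot}{\cdot}$ and $|\cdot|$ denote the
entrywise inner product and norm.  We write $\|M\|$ for the operator
norm, and $\|M\|_p$ for the $\ell^p$ norm of the singular values.  Thus
$\|M\|_2=|M|$, and H\"older's inequality holds for the norms
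$\|\cdot\|_p$ (see Bhatia~\cite[Ch.\ IV]{bhatia}).  {\it Positive\/}
means symmetric and positive semidefinite, and $M\preceq M'$ means that
$M'-M$ is positive.  Finally, $A\lesssim B$ means that $A/B$ is at most
an absolute constant.
\end{notn}

\begin{defn}
Let $M$ be a matrix on $X\otimes Y$.  Its {\it partial transpose\/}
$M^\Gamma$, its {\it realignment\/} $\widehat M$, and its {\it
marginals\/} $M_X$ and $M_Y$ are given by
\begin{align*}
M^\Gamma(ab,a'b')&=M(a'b,ab'), & \widehat M(aa',bb')&=M(ab,a'b'),\\
M_X(a,a')&=\sum_b M(ab,a'b), & M_Y(b,b')&=\sum_a M(ab,ab').
\end{align*}
For positive $M$, we put $\mu(M)=(\|M_X\|\,\|M_Y\|)^{1/2}$.  We use the
same terms for matrices on any tensor product of two spaces.
\end{defn}

Partial transposition and realignment only permute entries, so they
preserve inner products.  In particular,
$\ip{M^\Gamma}{M'}=\ip{M}{M'^\Gamma}$.  If $M$ is symmetric, then so is
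$M^\Gamma$, and $M^\Gamma$ may equally well be obtained by exchanging $b$
and $b'$.  Taking marginals preserves the order $\preceq$.

We will need the following standard estimate.

\begin{prop}\label{prop:realign}
If $M$ is positive, then $\|\widehat M\|\le\mu(M)$.
\end{prop}
\begin{proof}
Write $M(ab,a'b')=\sum_i A_i(a,b)A_i(a',b')$.  Then
$M_X=\sum A_iA_i\T$, $M_Y=\sum A_i\T A_i$, and
\[
\widehat M=\sum A_i\otimes A_i=\sum(A_i\otimes I)(I\otimes A_i).
\]
The last sum is the product of a block row of norm $\|M_X\|^{1/2}$ and a
block column of norm $\|M_Y\|^{1/2}$.
\end{proof}

\section{Polarization}
\label{sect:polar}

\begin{defn}
A {\it composition matrix of size $(r,s)$} is a positive matrix $G$ on
$X\otimes Y$ such that
\begin{equation}\label{eq:comp}
\ip{G(u\otimes v)}{u\otimes v}=|u|^2|v|^2
\end{equation}
for all $u\in X$ and $v\in Y$.  Its {\it multiplicity\/} is $t=|G|^2/d$.
\end{defn}

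Given \eqref{eq:sos}, write $f_z=\sum T(a,b,z)u_av_b$, and regard $T$ as
a linear map $X\otimes Y\to\R^N$.  Then $G=T\T T$ is a composition
matrix of rank at most $N$.  Conversely, every composition matrix has
such a factorization.  Note that the compression of $G$ to a subspace
$X'\otimes Y'$ is again a composition matrix, and that the definition is
symmetric in $X$ and $Y$.

\begin{notn}
From now on, $G=T\T T$ is a composition matrix, $H=G^\Gamma$, and
$W=G-I$.
\end{notn}

\begin{thm}\label{thm:polar}
We have
\begin{gather}
H=2I-G,\qquad W^\Gamma=-W, \label{eq:skew}\\
G_X=sI,\qquad G_Y=rI,\qquad \tr G=d, \label{eq:marg}\\
\|G\|\le n,\qquad \|\G\|\le n, \label{eq:norms}\\
d/N\le t\le d. \label{eq:rank}
\end{gather}
\end{thm}
\begin{proof}
Polarizing \eqref{eq:comp} in both $u$ and $v$, and using the symmetry
of $G$, we get
\[
G(ab,a'b')+G(a'b,ab')=2\delta_{aa'}\delta_{bb'},
\]
which is \eqref{eq:skew}.  Setting $b=b'$, resp.\ $a=a'$, and summing
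gives \eqref{eq:marg}.

Any $w\in X\otimes Y$ is a sum $\sum c_i\,u_i\otimes v_i$ of at most
$\min(r,s)\le n$ terms, with $u_i,v_i$ unit vectors and
$\sum c_i^2=|w|^2$.  Hence $|Tw|\le\sum|c_i|\le n^{1/2}|w|$, and
$\|G\|\le n$.  The bound on $\|\G\|$ follows from \eqref{eq:marg} and
Proposition \ref{prop:realign}.  Finally, $G$ has at most $N$ nonzero
eigenvalues, which are positive and have sum $d$, so
$d^2/N\le|G|^2\le d^2$.
\end{proof}

By \eqref{eq:rank}, both Main Theorems will follow from upper bounds on
the multiplicity.  The next example relates \eqref{eq:skew} to code
loops.

\begin{exmp}\label{exmp:codeloop}
Let $L$ be a code loop~\cite{griess}, that is, a Moufang loop with a
central subgroup $\{\pm1\}$ such that $C=L/\{\pm1\}$ is an elementary
abelian 2-group.  For $c\in C$, let $\sigma(c)=\pm1$ be the square of a
preimage of $c$.  Taking coset representatives as an orthonormal basis,
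we obtain a bilinear multiplication on $\R^C$.  Let $G$ be its Gram
matrix.

The entries $G(ab,a'b')$, for fixed $a$ and $a'$, form the orthogonal
matrix $M=L_a^{-1}L_{a'}$, where $L_a$ is left multiplication by $a$.
By the Moufang law, $M^2=L_a^{-1}L_{a'a^{-1}a'}=\sigma(c)I$, where $c$
is the image of $a'a^{-1}$ in $C$.  Therefore,
\[
G^\Gamma(ab,a'b')=\sigma(c)\,G(ab,a'b'),
\]
and \eqref{eq:skew} holds precisely when $\sigma(c)=-1$ for all
$c\neq1$.

Now, Hsu~\cite[Sects.\ 3--4]{hsu} shows that $\sigma$ polarizes to the
commutator $\chi$, that $\chi$ polarizes to the associator $\alpha$, and
that $\alpha$ is trilinear.  If $\sigma=-1$ away from the identity, then
$\alpha=-1$ on every independent triple, and trilinearity forces
$\dim C\le3$.  This is the $1,2,4,8$ theorem for code loops.  (Compare
Morier-Genoud and Ovsienko~\cite{mgo}.)
\end{exmp}

So \eqref{eq:skew} is the general form of the condition $\sigma=-1$.  In
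the example, the obstruction appears at the level of triples, as it
does in our general argument.

\section{Triple products}
\label{sect:triple}

In this section, $\psi$ is a real function of the eight indices
$a_1,b_1$, $a_2,b_2$, $a_3,b_3$, $x,y$.  We call the pair $(a_i,b_i)$
the {\it $i$th site}.  For a matrix $M$ on $X\otimes Y$, we write $M_i$
for $M$ acting at the $i$th site.  Operators at different sites commute.

\begin{defn}
We say that $\psi$ is {\it split\/} if $\psi=UV$, where $U$ and $V$
depend on complementary sets of indices, and each of these sets contains
exactly one index from every site.  The {\it image\/} of $\psi$ is the
tensor
\[
\varphi(z_1,z_2,z_3,x,y)=\sum
T(a_1,b_1,z_1)\,T(a_2,b_2,z_2)\,T(a_3,b_3,z_3)\,\psi,
\]
where the sum is over the six site indices.
\end{defn}

Note that $|\varphi|^2=\ip{\psi}{G_1G_2G_3\psi}$.  The following theorem
is our analogue of Hsu's argument that $\alpha^3=\alpha^{-3}$.

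\begin{thm}\label{thm:triple}
If $\psi$ is split, then
\begin{equation}\label{eq:triple}
|\varphi|^2=\sum_{i<j}\ip{G_i\psi}{G_j\psi}-2|\psi|^2.
\end{equation}
\end{thm}
\begin{proof}
For symmetric matrices $A,B,C$ on $X\otimes Y$, put
$[A,B,C]=\ip{\psi}{A_1B_2C_3\psi}$.  Written out, this is a sum over $x$,
$y$, and an unprimed and a primed copy of each site index.  Each term
contains $U$ twice, once with unprimed and once with primed site
indices.

Exchange the unprimed and primed copies of the three site indices
belonging to $U$.  This interchanges the two factors $U$, leaves the
factors $V$ alone, and partially transposes each of $A$, $B$, and $C$.
Hence
\[
[A,B,C]=[A^\Gamma,B^\Gamma,C^\Gamma].
\]
By \eqref{eq:skew}, a bracket with entries in $\{I,W\}$ therefore
vanishes if $W$ occurs an odd number of times.  Expanding $G=I+W$, we
obtain
\begin{align*}
[G,G,G]&=|\psi|^2+[W,W,I]+[W,I,W]+[I,W,W],\\
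[G,G,I]&=|\psi|^2+[W,W,I],
\end{align*}
and similarly for the other two pairs of sites.  The theorem follows.
\end{proof}

\section{Two exchange formulas}
\label{sect:exchange}

We now look for split tensors whose images are large.  In each case, we
detect this by pairing $\varphi$ with the tensor
\[
\xi(z_1,z_2,z_3,x,y)=\sum_{a,b}T(a,y,z_1)\,T(a,b,z_2)\,T(x,b,z_3).
\]
Summing over $z_1,z_2,z_3$ gives
\begin{equation}\label{eq:pairing}
\ip{\varphi}{\xi}=\sum G(a_1b_1,ay)\,G(a_2b_2,ab)\,G(a_3b_3,xb)\,\psi,
\end{equation}
where the sum is over all indices.

\begin{prop}\label{prop:detect}
Suppose that $\ip{\varphi}{\xi}=\ip{S\T S}{H}$ for some matrix $S$ on
$X\otimes Y$.  Then
\[
|\varphi|\ge\frac{\ip{S}{G}^2}{d^2}-\frac{2|S|^2}{d}.
\]
\end{prop}
\begin{proof}
By \eqref{eq:marg},
\[
|\xi|^2=\sum_{a,b,a',b'}G_X(a,a')\,G(ab,a'b')\,G_Y(b,b')=d\tr G=d^2.
\]
Also, $\ip{S}{G}=\ip{SG^{1/2}}{G^{1/2}}$, so the Cauchy--Schwarz
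inequality gives $\ip{S}{G}^2\le d\,\ip{S\T S}{G}$.  Since $H=2I-G$,
\[
d\,|\varphi|\ge-\ip{\varphi}{\xi}=\ip{S\T S}{G}-2|S|^2
\ge\ip{S}{G}^2/d-2|S|^2. \qedhere
\]
\end{proof}

\begin{thm}\label{thm:first}
Let $F$ be a symmetric matrix commuting with $G$, and let $\psi=UV$,
where
\begin{equation}\label{eq:firstsplit}
U=F(a_1y,a_3b_2),\qquad V=F(xb_3,a_2b_1).
\end{equation}
Then $\psi$ is split, and
\[
|\varphi|\ge\frac{(\tr H^2F)^2}{d^2}-\frac{2\tr H^2F^2}{d}.
\]
\end{thm}
\begin{proof}
The site indices of $U$ are $a_1,b_2,a_3$, and those of $V$ are
$b_1,a_2,b_3$, so $\psi$ is split.  Put $R=HF$ and $S=R^\Gamma$.  By
\eqref{eq:skew}, $H$ commutes with $F$, so $R$ and $S$ are symmetric.

In \eqref{eq:pairing}, substitute
\[
G(a_1b_1,ay)=H(ab_1,a_1y),\qquad G(a_3b_3,xb)=H(a_3b,xb_3),
\]
and sum over $a_1,y$ and over $x,b_3$.  This gives
\[
\ip{\varphi}{\xi}=\sum R(a_3b,a_2b_1)\,R(ab_1,a_3b_2)\,G(a_2b_2,ab).
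\]
Making one exchange in each of the three factors, we obtain
\[
\ip{\varphi}{\xi}=\sum S(a_2b,a_3b_1)\,S(a_3b_1,ab_2)\,H(ab_2,a_2b)
=\tr S^2H.
\]
Finally, $\ip{S}{G}=\ip{R}{H}=\tr H^2F$ and $|S|^2=|R|^2=\tr H^2F^2$, so
Proposition \ref{prop:detect} applies.
\end{proof}

Our second formula is needed only for Main Theorem \ref{main:power}.

\begin{thm}\label{thm:second}
Let $e=\|\G\|_4^4/d^2$, and let $\psi=UV$, where
\[
U=(\G\G\T)(a_1a_2,a_3x),\qquad V=(\G\T\G)(b_1y,b_3b_2).
\]
Then $\psi$ is split, $|\psi|^2=d^4e^2$, and $|\varphi|\ge d^2(e^2-2e)$.
\end{thm}
\begin{proof}
The first assertion is clear, and the second holds because
$|U|^2=|V|^2=\|\G\|_4^4$.  Let $S$ be the matrix with
$\widehat S=\G\G\T\G$.  In \eqref{eq:pairing}, substitute
\[
G(a_1b_1,ay)=\G(a_1a,b_1y),\qquad G(a_3b_3,xb)=\G(a_3x,b_3b),
\]
and sum over $b_1,y$ and over $a_3,x$.  This gives
\begin{align*}
\ip{\varphi}{\xi}
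&=\sum\widehat S(a_1a,b_3b_2)\,\widehat S(a_1a_2,b_3b)\,G(a_2b_2,ab)\\
&=\sum S(a_1b_3,ab_2)\,S(a_1b_3,a_2b)\,H(ab_2,a_2b)=\ip{S\T S}{H}.
\end{align*}
Now $\ip{S}{G}=\ip{\widehat S}{\G}=d^2e$, while
$|S|^2=\|\G\|_6^6\le d^3e$ by \eqref{eq:norms}.  The theorem follows
from Proposition \ref{prop:detect}.
\end{proof}

\section{The explicit bound}
\label{sect:explicit}

\begin{thm}\label{thm:explicit}
Every composition matrix has multiplicity $t\le4d^{2/5}$.
\end{thm}
\begin{proof}
Suppose that $t>4d^{2/5}$.  Since $t\le d$, we have $d>10$, and so
$t>8$.  Put $\theta=t/2$, and let $P$ be the orthogonal projection onto
the sum of the eigenspaces of $G$ with eigenvalue at least $\theta$.
Define $\psi$ by \eqref{eq:firstsplit}, with $F=P$.

We first bound $|\varphi|$ from below.  We have $\tr H^2=|G|^2=td$.  An
eigenvalue $\lambda<\theta$ of $G$ contributes
$(\lambda-2)^2\le(\theta-4)\lambda+4$ to this trace.  As $\tr G=d$ and
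$\theta>4$, these eigenvalues contribute at most $\theta d$ in all.
Therefore, $q=(\tr H^2P)/d$ satisfies $q\ge t/2>4$, and Theorem
\ref{thm:first} gives
\begin{equation}\label{eq:lower}
|\varphi|\ge q^2-2q\ge q^2/2\ge t^2/8.
\end{equation}

Next, we bound $|\varphi|$ from above.  Since $P^2=P$, summing over the
indices away from the $i$th site shows that, for each $i$,
\[
|G_i\psi|^2=\ip{G^2}{P_X\otimes P_Y}.
\]
However, $P\preceq G/\theta$, so \eqref{eq:marg} implies
$P_X\otimes P_Y\preceq(d/\theta^2)I$.  Hence
$|G_i\psi|^2\le td^2/\theta^2=4d^2/t$.  By Theorem \ref{thm:triple} and
the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:upper}
|\varphi|^2\le12d^2/t.
\end{equation}

Together, \eqref{eq:lower} and \eqref{eq:upper} give
$t^5\le768d^2<4^5d^2$, a contradiction.
\end{proof}

\begin{proof}[{\bf Proof of Main Theorem \ref{main:explicit}}]
By \eqref{eq:rank} and Theorem \ref{thm:explicit}, we have
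$N\ge d/t\ge\frac14d^{3/5}$.
\end{proof}

\section{The exponent $16/13$}
\label{sect:power}

To do better, we estimate the terms $\ip{G_i\psi}{G_j\psi}$ in
\eqref{eq:triple} more carefully.  Theorem \ref{thm:second} will show
that $\|\G\|_4$ is small, and this in turn will make those terms small
for the tensor of Theorem \ref{thm:first}.

\begin{defn}
Fix two sites $i,j$, and name their indices $p_i,q_i$ and $p_j,q_j$,
where each pair is $(a,b)$ in either order.  We read $G(ba,b'a')$ as
$G(ab,a'b')$.  For positive matrices $\rho$ and $\omega$, indexed by
$(p_i,p_j)$ and $(q_i,q_j)$ respectively, put
\begin{multline*}
\Theta(\rho,\omega)=\sum G(p_iq_i,p_i'q_i')\,G(p_jq_j,p_j'q_j')\\
\cdot\rho(p_ip_j,p_i'p_j')\,\omega(q_iq_j,q_i'q_j').
\end{multline*}
\end{defn}

Suppose that $\psi=UV$ is split, with the $p$'s belonging to $U$ and the
$q$'s to $V$.  The {\it marginal of $U$ on the sites $i,j$} is the
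positive matrix $\rho$ obtained by summing the product of two copies of
$U$ over their remaining indices.  If $\omega$ is the corresponding
marginal of $V$, then
\begin{equation}\label{eq:theta}
\ip{G_i\psi}{G_j\psi}=\Theta(\rho,\omega),\qquad
|\psi|^2=\tr\rho\cdot\tr\omega.
\end{equation}
We have two estimates for $\Theta$.

\begin{prop}\label{prop:holder}
We have $\Theta(\rho,\omega)\le\|\G\|_4^2\,|\rho|\,\mu(\omega)$.  The
same holds with $\rho$ and $\omega$ interchanged on the right.
\end{prop}
\begin{proof}
Group each index with its primed copy.  The defining sum becomes
$\tr(A\T\widehat\rho\,B\,\widehat\omega\T)$, where each of $A$ and $B$
is $\G$ or $\G\T$.  Now apply H\"older's inequality with exponents
$4,2,4,\infty$, and Proposition \ref{prop:realign}.
\end{proof}

\begin{prop}\label{prop:small}
Suppose that every compression $G'$ of $G$ to a subspace
$X'\otimes Y'$ satisfies $|G'|^2\le K(\dim X'\dim Y')^{18/13}$.  Then
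\[
\Theta(\rho,\omega)\le7Kd^{5/13}\,\tr\rho\cdot\tr\omega.
\]
\end{prop}
\begin{proof}
By linearity, we may assume that $\rho$ and $\omega$ have rank one, so
that
\[
\rho(p_ip_j,p_i'p_j')=M(p_i,p_j)M(p_i',p_j')
\]
for a matrix $M$, and $\omega$ comes from a matrix $M'$ in the same way.
Then $\tr\rho=|M|^2$, $\tr\omega=|M'|^2$, and
\[
\Theta(\rho,\omega)^{1/2}=|T(M\otimes M')T\T|.
\]

First, suppose that $M$ and $M'$ are partial isometries of ranks $l$ and
$m$, and put $E=M\otimes M'$.  Then $|TET\T|^2=\ip{E\T GE}{G}$.  By the
Cauchy--Schwarz inequality, this is at most the product of the norms of
the compressions of $G$ to the ranges of $E$ and $E\T$.  Hence
$|TET\T|\le K^{1/2}(lm)^{9/13}$.

In general, let $c_1\ge\dots\ge c_h>0$ be the nonzero singular values of
$M$, and put $c_{h+1}=0$.  Then $M=\sum_l(c_l-c_{l+1})E_l$, where $E_l$
is a partial isometry of rank $l$.  Summation by parts and the
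Cauchy--Schwarz inequality give
\[
\sum_l(c_l-c_{l+1})\,l^{9/13}\le\sum_lc_l\,l^{-4/13}
\le(13/5)^{1/2}\,h^{5/26}\,|M|.
\]
Decompose $M'$ likewise, and use the triangle inequality.  We obtain
\[
\Theta(\rho,\omega)\le
(13/5)^2K(\rank M\cdot\rank M')^{5/13}\,|M|^2|M'|^2.
\]
Since $\rank M\cdot\rank M'\le d$, the proposition follows.
\end{proof}

\begin{thm}\label{thm:power}
Every composition matrix has multiplicity $t\lesssim d^{5/13}$.
\end{thm}
\begin{proof}
Fix an integer $n_0$.  Let $K$ be the maximum of $|G|^2/d^{18/13}$ over
all composition matrices with $r,s\le n_0$; the maximum exists by
compactness.  We must bound $K$ independently of $n_0$, and we may
assume that $K\ge64$.  Proposition \ref{prop:small} applies, with this
$K$, to all of these matrices.

{\it Step 1: flattening the marginals.}  Let $G$ attain the maximum.
Let $X'$ be spanned by the eigenvectors of $(G^2)_X$ with eigenvalue at
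most $8|G|^2/r$, and let $Y'$ be spanned by those of $(G^2)_Y$ with
eigenvalue at most $8|G|^2/s$.  Both marginals have trace $|G|^2$, so
$X'$ and $Y'$ have codimension at most $r/8$ and $s/8$.

Let $\Pi$ be the projection onto $X'\otimes Y'$, and let $G'$ be the
corresponding compression, so that $|G'|=|T\Pi T\T|$.  The orthogonal
complement of $X'\otimes Y'$ is the sum of $X'^\perp\otimes Y$ and
$X'\otimes Y'^\perp$, each of dimension at most $d/8$.  By the triangle
inequality and the definition of $K$,
\[
|G|=|TT\T|\le|G'|+2K^{1/2}(d/8)^{9/13}\le|G'|+\tfrac12|G|.
\]
Furthermore, $G'^2\preceq\Pi G^2\Pi$.  So the marginals of $G'^2$ have
norm at most $8|G|^2/r$ and $8|G|^2/s$.

We now replace $G$ by $G'$, and redefine $r,s,d,n,t$ accordingly.  This
multiplies each of $r$ and $s$ by a factor between $7/8$ and 1.  Putting
\[
k=Kd^{5/13}=Kn^{10/13},
\]
we have
\begin{equation}\label{eq:flat}
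t\ge k/4,\qquad (G^2)_X\preceq16ks\,I,\qquad (G^2)_Y\preceq16kr\,I.
\end{equation}
By \eqref{eq:marg}, $H^2=4I-4G+G^2$ has the same marginals as $G^2$.  It
remains to show that $k\lesssim n^{10/13}$.

{\it Step 2: the realignment is small.}  Take $\psi$ and $e$ as in
Theorem \ref{thm:second}.  By Theorem \ref{thm:triple},
\eqref{eq:theta}, and Proposition \ref{prop:small},
\[
|\varphi|^2\le21k\,|\psi|^2=21k\,d^4e^2.
\]
If $e\ge4$, then $|\varphi|^2\ge d^4e^4/4$, so that $e^2\le84k$.  In any
case,
\begin{equation}\label{eq:four}
\|\G\|_4^2=d\,e^{1/2}\lesssim n^2k^{1/4}.
\end{equation}

{\it Step 3: a large image.}  For the rest of the proof, let $\psi$ be
given by \eqref{eq:firstsplit}, with $F=G$.  Put $\tau=(\tr H^2G)/d$.
Letting $\lambda$ run over the eigenvalues of $G$, we have
\[
\sum\lambda=d,\qquad \sum\lambda(\lambda-2)=(t-2)d,\qquad
\sum\lambda(\lambda-2)^2=\tau d.
\]
The Cauchy--Schwarz inequality and \eqref{eq:flat} therefore give
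\begin{equation}\label{eq:tau}
\tau\ge(t-2)^2\ge k^2/64\ge64n.
\end{equation}
Also, $\lambda^3\le4\lambda(\lambda-2)^2+16\lambda$, so
$\tr G^3\lesssim\tau d$.  By \eqref{eq:norms}, we have
$\tr H^2G^2\le n\tau d$, and Theorem \ref{thm:first} yields
\begin{equation}\label{eq:large}
|\varphi|\ge\tau^2-2n\tau\ge\tau^2/2.
\end{equation}

{\it Step 4: the sites $1,3$.}  Recall that $U=G(a_1y,a_3b_2)$ and
$V=G(xb_3,a_2b_1)$.  The marginal of $U$ on $(a_1,a_3)$ is $\G\G\T$, and
that of $V$ on $(b_3,b_1)$ is $\G\T\G$.  Both have norm
$|\cdot|$ equal to $\|\G\|_4^2$.  The two marginals of $\G\G\T$ are
equal to $(G^2)_X$, and those of $\G\T\G$ are equal to $(G^2)_Y$.  By
\eqref{eq:flat}, one of $\G\G\T$ and $\G\T\G$ therefore has
$\mu\le16k\min(r,s)\le16kn$.  Proposition \ref{prop:holder} and
\eqref{eq:four} give
\begin{equation}\label{eq:onethree}
\ip{G_1\psi}{G_3\psi}\lesssim n^5k^{3/2}.
\end{equation}

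{\it Step 5: the sites $1,2$ and $2,3$.}  We may also write
$U=H(a_3y,a_1b_2)$ and $V=H(a_2b_3,xb_1)$.  Hence the marginals of $U$
and $V$ on the sites $1,2$ are $H^2$ and $G^2$, and their marginals on
the sites $2,3$ are $G^2$ and $H^2$.  In both cases, we must estimate
$\Theta(G^2,H^2)$.

Put $\Lambda=\tau^{3/5}k^{-1/10}$.  By \eqref{eq:tau} and $k\ge64$, we
have $\Lambda\ge8$.  Write $G^2=A+A'$ and $H^2=B+B'$, where $A$ and $B$
are the parts on the eigenspaces of $G$ with eigenvalue at most
$\Lambda$.  All four matrices are positive, and
\begin{gather*}
|A|^2,\ |B|^2\le16d+\Lambda\tr G^3\lesssim\Lambda\tau d,\\
\tr B'\le\tr A'\le(\tr G^3)/\Lambda\lesssim\tau d/\Lambda.
\end{gather*}
Moreover, $\mu(H^2)$ and $\mu(A')$ are at most $16kn$, by
\eqref{eq:flat}.  Now,
\[
\Theta(G^2,H^2)=\Theta(A,H^2)+\Theta(A',B)+\Theta(A',B').
\]
Apply Proposition \ref{prop:holder} and \eqref{eq:four} to the first two
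terms, and Proposition \ref{prop:small} to the third.  We obtain
\begin{equation}\label{eq:onetwo}
\Theta(G^2,H^2)\lesssim
n^4k^{5/4}(\Lambda\tau)^{1/2}+n^4k\,\tau^2\Lambda^{-2}
=2n^4k^{6/5}\tau^{4/5}.
\end{equation}

{\it Step 6: comparison.}  Substituting \eqref{eq:large},
\eqref{eq:onethree}, and \eqref{eq:onetwo} into Theorem
\ref{thm:triple}, we see that
\[
\tau^4\lesssim n^5k^{3/2}+n^4k^{6/5}\tau^{4/5}.
\]
Recall that $k^2\lesssim\tau$.  If the first term on the right is the
larger, then $k^{13/2}\lesssim n^5$.  If the second is the larger, then
$k^{26/5}\lesssim n^4$.  Either way, $k\lesssim n^{10/13}$, and so
$K\lesssim1$.
\end{proof}

\begin{proof}[{\bf Proof of Main Theorem \ref{main:power}}]
By \eqref{eq:rank} and Theorem \ref{thm:power}, we have
$d\le Nt\lesssim Nd^{5/13}$, that is, $d^{8/13}\lesssim N$.
\end{proof}

We record two consequences.

\begin{cor}
Main Theorems \ref{main:power} and \ref{main:explicit} hold over every
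formally real field.
\end{cor}
\begin{proof}
A formula of a given size is a solution of a finite system of polynomial
equations with integer coefficients.  A solution over a formally real
field lies in a real closed field, so by Tarski's transfer principle,
there is a solution over $\R$.
\end{proof}

\begin{cor}
Let $A_1,\dots,A_r$ be real $N\times s$ matrices such that
$A_i\T A_j+A_j\T A_i=2\delta_{ij}I$ for all $i,j$.  Then
$r\lesssim(N/s)^{13/8}s^{5/8}$.
\end{cor}
\begin{proof}
The map $(u,v)\mapsto\sum u_iA_iv$ is a formula of size $[r,s,N]$, so
$rs\lesssim N^{13/8}$.
\end{proof}

\begin{rem}
We have not determined the order of $S_\R(n)$, which we now know to lie
between constant multiples of $n^{16/13}$ and $n^2/\log n$.  Also, our
proofs use the positivity of $G$, and so give no bound for $S_\C(n)$.
By~\cite{hwy:circuits}, a bound $S_\C(n)\ge n^{1+\epsilon}$ would imply
an exponential lower bound for noncommutative circuits computing the
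permanent.  That problem is not affected by our results.
\end{rem}

\end{document}
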